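\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Scalar Curvature Rigidity of Metrics\\ with Almost Parallel Ricci Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Llarull-type rigidity theorem for closed manifolds of positive Ricci curvature that satisfy an explicit inequality between the sectional curvature and the derivative of the Ricci tensor. In particular, every metric that is $C^3$-close to a symmetric metric of compact type is scalar curvature rigid. The sine cones over these manifolds, with their tips removed, are rigid as well. There is no condition on spin structures, on the holonomy or on the Euler characteristic, and the sectional curvature may change sign. The proof alternates a discrete harmonic map flow with an enlargement of the metric.
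\end{abstract}

\section{Introduction}

A theorem of Llarull \cite{Llarull} says that the round metric on the sphere cannot be enlarged without lowering the scalar curvature somewhere. Gromov calls metrics with this property extremal and asks which metrics they are \cite{Gromov}. Goette and Semmelmann proved extremality for manifolds with nonnegative curvature operator and non-zero Euler characteristic \cite{GS1}, and for K\"ahler metrics of positive Ricci curvature \cite{GS2}. The remaining compact symmetric spaces were treated very recently in \cite{Sym}. Warped products were studied by Cecchini and Zeidler \cite{CZ}, by B\"ar, Brendle, Hanke and Wang \cite{BBHW}, and by Wang and Xie \cite{WX}. The last two papers cover the sphere with two opposite points deleted. All of these works use Dirac operators. For the round sphere, the spin hypothesis was removed in dimension four in \cite{CWXZ}, and in all dimensions by Wang, Wang, Xie and Zhu \cite{WWXZ}.

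Away from spheres, these curvature conditions are fragile. A simply connected closed manifold with nonnegative curvature operator that is not a sphere has reduced holonomy, and a generic perturbation destroys this. In dimension four, Bettiol and Goodman \cite{BG} weakened the condition enough to cover a neighborhood of the Fubini--Study metric on $\mathbb{CP}^2$. In higher dimensions we know of no earlier open set of extremal metrics on a manifold that is not covered by a sphere. We show here that such sets exist on all symmetric spaces of compact type.

We write $R_g$ for the scalar curvature of $g$. Norms of tensors are Hilbert--Schmidt norms, and $\|\cdot\|$ is the operator norm. Let $(N,g_N)$ be a closed connected Riemannian manifold of dimension $n\ge2$. Let $R_N$ be its scalar curvature and $\sec_{\min}(y)$ its least sectional curvature at $y$. We call $N$ \emph{admissible} if there is a constant $\kappa>0$ such that, at each point,
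\begin{equation}\label{adm}
 \Ric\ge\kappa\, g_N\qquad\text{and}\qquad \frac{5}{\kappa^2}\,|\nabla\Ric|^2\le n\sec_{\min}+\frac{\kappa}{50n}.
\end{equation}
Admissibility is invariant under scaling.

\begin{theorem}\label{closed}
Let $N$ be admissible and oriented, of dimension $n\ge3$. Let $(M,g)$ be a closed connected oriented $n$-manifold, and let $f\colon M\to N$ be a smooth map such that
\begin{itemize}\itemsep=0pt
\item $\deg f\neq0$,
\item $f$ is $1$-Lipschitz,
\item $R_g\ge R_N\circ f$.
\end{itemize}
Then $f$ is a Riemannian covering.
\end{theorem}

If $\Ric$ is parallel and positive and $\sec\ge0$, then both inequalities in \eqref{adm} are strict for small $\kappa$. This gives:

\begin{Corollary}
Let $g_*$ be a metric with parallel positive Ricci tensor and nonnegative sectional curvature on a closed connected oriented manifold of dimension at least $3$, for instance a symmetric metric of compact type. Then the conclusion of Theorem~\ref{closed} holds for every metric $g_N$ in a $C^3$-neighborhood of $g_*$.
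\end{Corollary}

\begin{Example}
The corollary applies near the standard metrics on $\mathbb{CP}^k$ and $\mathbb{HP}^k$ for $k\ge2$, on Grassmannians, on compact semisimple Lie groups, and on products of spheres of dimension at least $2$ with arbitrary radii. A generic nearby metric has holonomy $\mathrm{SO}(n)$ and no isometries. If the rank is at least $2$, some nearby metrics have sectional curvatures of both signs.
\end{Example}

\begin{Example}
Admissible metrics need not be close to a model. Every metric with $\sec\ge1$ and $5|\nabla\Ric|^2\le n(n-1)^2$ is admissible. So is every Einstein metric with $\Ric=\kappa g_N$, $\kappa>0$, and $\sec\ge-\kappa/(50n^2)$.
\end{Example}

Our second result extends the theorem on the twice punctured sphere in \cite{BBHW,WX}, which is the case where $N$ is the unit sphere and the domain is spin.

\begin{theorem}\label{cone}
Let $N$ be admissible and oriented, of dimension $n\ge2$, and equip $N\times(0,\pi)$ with the metric $g_0=d\theta\otimes d\theta+\sin^2\theta\,g_N$. Let $(\Omega,g)$ be a connected oriented $(n+1)$-manifold without boundary, not assumed complete. Let $\Phi\colon\Omega\to N\times(0,\pi)$ be a smooth map such that
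\begin{itemize}\itemsep=0pt
\item $\Phi$ is proper and $\deg\Phi\ne0$,
\item $\Phi$ is $1$-Lipschitz,
\item $R_g\ge R_{g_0}\circ\Phi$.
\end{itemize}
Then $\Phi$ is a Riemannian covering.
\end{theorem}

\begin{Remark}
The Dirac operator results above for closed manifolds allow maps that only contract areas. We do not obtain this. Without spin, the area version is open even for the round sphere \cite{WWXZ}. Also, since \eqref{adm} involves $\nabla\Ric$, Theorem~\ref{closed} does not cover every metric with nonnegative curvature operator.
\end{Remark}

Both theorems come from a deformation result that involves no topology. For a nonnegative symmetric endomorphism $P$ of $T_yN$ with trace-free part $\mathring P$, put
\[
 w(P)=\frac{|\mathring P|^2}{\tr P},\qquad w(0)=0,\qquad W_N(P)=\langle\Ric,P\rangle+\frac{\kappa}{50}\,w(P).
\]
For a map $f\colon(X,g)\to N$, let $P_f=df\,df^*$. For a continuous function $U$ on $X$, let $\lambda(g,U)$ be the lowest eigenvalue of $-4\Delta_g+R_g-U$.

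\begin{theorem}\label{deform}
Let $N$ be admissible. Let $(X,g)$ be a closed connected manifold of any dimension, and let $f\colon X\to N$ be a smooth map with $\lambda(g,W_N(P_f))>c$. Then there are metrics $g_j\ge g$ and smooth maps $f_j$ homotopic to $f$ such that
\[
 \lambda(g_j,0)>c\qquad\text{and}\qquad \sup_X|df_j|_{g_j}\to0 .
\]
\end{theorem}

Thus a sharp comparison with $N$ follows from any non-sharp bound on the scalar curvature of manifolds with a strongly contracting map to $N$. We take that bound from \cite{WWXZ}. For spin domains, Listing's theorem \cite{Listing} suffices.

The idea behind Theorem~\ref{deform} is to move $f$ by the harmonic map heat flow while the metric grows at the rate $f^*g_N$ and a reference measure stays fixed. The Ricci curvature of the domain then cancels between the variation of Perelman's weighted scalar curvature \cite{Perelman} and the Bochner formula of Eells and Sampson \cite{ES}. We never construct this flow. We use discrete steps whose size does not depend on the geometry of $X$.

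Several ingredients are borrowed. Enlarging a metric by a sweep of graphs, one for each coordinate of a map, with the measure fixed, is a technique of the OpenAI preprints \cite{OAI1,OAI2}. The underlying graph identity goes back to Schoen and Yau \cite{SY}. Harmonic map flow is coupled with Ricci flow in \cite{Muller}, and this coupling is applied to Llarull's theorem in \cite{LT}. DeTurck and Koiso \cite{DK} exploited the fact that the identity map from $(N,g_N)$ to $(N,\Ric)$ is harmonic. What is new here is a form of the sweep that loses nothing for a curved target, and the use of the non-quadratic term $w$, which makes the curvature condition open.

\section{Proof of Theorem~\ref{deform}}

\subsection{Weighted scalar curvature}

For a smooth positive density $\mu=e^{-\phi}dv_g$, put
\[
 R(g,\mu)=R_g+2\Delta_g\phi-|d\phi|^2 .
\]
Throughout, $\dv$ is the divergence with respect to $\mu$. It does not depend on the metric. We write $\Delta_\mu=\dv\nabla$. For smooth $\chi>0$ we have
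\begin{equation}\label{weight}
 R(g,\chi^2\mu)=R(g,\mu)-4\chi^{-1}\Delta_\mu\chi .
\end{equation}

\begin{Lemma}\label{spectral}
Let $U$ be a continuous function on $X$.
\begin{itemize}\itemsep=0pt
\item[(i)] If $\lambda(g,U)>c$, then $R(g,\mu)\ge U+c'$ for some $\mu$ and some $c'>c$.
\item[(ii)] If $R(g,\mu)+2\dv Z-|Z|^2\ge U+c$ almost everywhere for some $\mu$ and some Lipschitz vector field $Z$, then $\lambda(g,U)\ge c$.
\end{itemize}
\end{Lemma}

\begin{proof}
For (i), approximate $U$ by a smooth function, let $\chi$ be the first eigenfunction, and take $\mu=\chi^2dv_g$. For (ii), note that the quadratic form of $-4\Delta_g+R_g$ at $e^{-\phi/2}\chi$ equals $\int(4|d\chi|^2+R(g,\mu)\chi^2)\,d\mu$. Moreover, $\int(2\dv Z-|Z|^2)\chi^2\,d\mu\le4\int|d\chi|^2\,d\mu$ by integration by parts.
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{Lemma}[cf.\ \cite{OAI1,OAI2,SY}]\label{graph}
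For $u\in C^\infty(X)$, put $L=(1+|du|^2)^{1/2}$, $V=L^{-1}\nabla u$ and $g'=g+du\otimes du$. Then
\begin{equation}\label{graphid}
 R(g',\mu)-R(g,\mu)=(\dv V)^2+2V(\dv V)+L^{-2}|\nabla^2u|_{g'}^2+|d\log L|_{g'}^2 .
\end{equation}
Let $I$ be an open interval containing $0$, and let $h\colon I\to\R$ be a smooth bijection with $h'>0$ and $h(0)=0$. Then for every $f\in C^\infty(X)$ there is a smooth $u$ with $\dv V=h(u-f)$.
\end{Lemma}

\subsection{The energy density}

The function $W_N(P_f)$ is unchanged when $g_N$ is rescaled, so we assume $\kappa=1$ in the rest of this section. A prime on a function of $P$ denotes its gradient with respect to $P$. We write $P=qq^*$, where $q$ is a linear map from a Euclidean space to $T_yN$, and $q_i=q(e_i)$ for an orthonormal basis $e_i$.

\begin{Lemma}\label{wlemma}
Let $q\ne0$, and let $\dot w'$ be the derivative of $w'$ when $q$ is varied in the direction $\dot q$. Then
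\[
 \|w'\|\le2,\qquad \|\dot w'\|\le16\,\frac{|\dot q|}{|q|},\qquad \langle w',P^2\rangle\ge\frac1n|\mathring P|^2 .
\]
If $P\le1$, then $w(P)\le\frac1n\tr(1-P)$.
\end{Lemma}

\begin{proof}
With $t=\tr P=|q|^2$ we have $w=|P|^2/t-t/n$ and
\[
 w'=\frac{2P}{t}-\Big(\frac{|P|^2}{t^2}+\frac1n\Big).
\]
Since $|P|\le t$, the first bound follows. Differentiating $w'$ produces four terms. Each has operator norm at most $4|\dot q|/|q|$, because $|\dot P|,|\dot t|\le2|q||\dot q|$. From $t\tr P^3\ge|P|^4$ we get
\[
 \langle w',P^2\rangle\ge\frac{|P|^4}{t^2}-\frac{|P|^2}{n}=\frac{|P|^2}{t^2}|\mathring P|^2\ge\frac1n|\mathring P|^2 .
\]
Finally, $P\le1$ gives $|P|^2\le t$, and hence $w\le1-t/n$.
\end{proof}

In particular $q\mapsto w(qq^*)$ is of class $C^{1,1}$. Half of its second derivative is $\langle w'\dot q+\dot w'q,\dot q\rangle$, which has absolute value at most $18|\dot q|^2$.

Embed $N$ isometrically in some $\R^m$, with second fundamental form $\II$. Put
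\[
 A_{ij}=\II(q_i,q_j),\qquad H=\sum_iA_{ii},\qquad
 \Gamma(P)=\sum_i\Big((\nabla_{q_i}\Ric)(q_i,\cdot)-\tfrac12(\nabla_{\cdot}\Ric)(q_i,q_i)\Big).
\]
Admissibility enters through $\Ric\ge1$ and the following inequality.

\begin{Lemma}\label{curv}
We have $\langle\Ric+\frac1{50}w',P^2\rangle+|A|^2-|H|^2\ge2|\Gamma(P)|^2$.
\end{Lemma}

\begin{proof}
Let $\lambda_i$ be the eigenvalues of $P$, and let $\sec_{ij}$ be the sectional curvatures of the planes spanned by an eigenbasis. By the Gauss equation,
\[
 \langle\Ric,P^2\rangle+|A|^2-|H|^2=\sum_{i<j}\sec_{ij}(\lambda_i-\lambda_j)^2\ge n\sec_{\min}|\mathring P|^2 .
\]
The map $\Gamma$ is linear in $P$, and $\Gamma(1)=0$ by the contracted Bianchi identity. Hence $|\Gamma(P)|\le\frac32|\nabla\Ric||\mathring P|$. Now use Lemma~\ref{wlemma} and \eqref{adm}.
\end{proof}

Let $\pi$ be the nearest point projection onto $N$. Choose $r>0$ and $C_0$ such that $\pi$ is smooth on the closed $2r\sqrt m$-neighborhood of $N$ and satisfies there
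\[
 \|d\pi_u\|\le2,\qquad \|d\pi_u\|^2\le1+C_0\operatorname{dist}(u,N).
\]
Put $K=3\sqrt m$. Fix $\Lambda\ge2$ so large that
\begin{equation}\label{Lambda}
 \Lambda r^2\ge2K^2\ge8K,\qquad \Lambda\ge mC_0^2+1,\qquad |H|^2\le(\Lambda-1)|P|^2\ \text{ for all }P .
\end{equation}
Fix $\alpha\in(0,1)$ so small that $W_0=W_N+\alpha\tr P$ still satisfies $\lambda(g,W_0(P_f))>c$ for the data in Theorem~\ref{deform}.

Below, $C$ denotes constants that depend only on $N\subset\R^m$ and $\dim X$. We will choose a small $\delta>0$, depending also on $\alpha$, and then a much smaller $\eps>0$ with $\eps+\sqrt\eps<\delta$. Take a smooth non-increasing function $\beta\colon[0,\infty)\to[0,1]$ and a number $\eps_0\in(0,\eps)$ such that
\begin{equation}\label{slow}
 \beta=1\text{ on }[0,\eps_0],\qquad \beta=0\text{ on }[\eps,\infty),\qquad |t\beta'(t)|+|t^2\beta''(t)|\le\eps .
\end{equation}
A slowly varying function of $\log t$ will do. Define
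\[
 W=\Lambda\tr P-W_1,\qquad W_1=\beta(|q|/\eps_0)\,(\Lambda\tr P-W_0).
\]
Then $W\ge0$, and $W=W_0$ for $|q|\le\eps_0^2$. Also $W_1=0$ for $|q|\ge\eps\eps_0$, so
\begin{equation}\label{Wsmall}
 |W_1|\le C\eps^2\eps_0^2 .
\end{equation}
We write $W_g(f)$ for $W(P_f)$, with $P_f$ computed in the metric $g$.

\begin{Proposition}\label{step}
One can choose $\eps$ and $c_1>0$, depending only on $N$, $\dim X$ and $\alpha$, so that the following holds. Let $g$ be any metric and $\mu$ any density on $X$, and let $f\colon X\to N$ be smooth with $|df|_g\le K$. Then there are a metric $\hat g\ge g$, a smooth map $F$ homotopic to $f$ and a Lipschitz vector field $Z$ such that $|dF|_{\hat g}\le2\sqrt m$ and, almost everywhere,
\begin{equation}\label{goal}
 \mathcal E:=\big(R(\hat g,\mu)+2\dv Z-|Z|_{\hat g}^2-W_{\hat g}(F)\big)-\big(R(g,\mu)-W_g(f)\big)\ge c_1|dF|_{\hat g}^4 .
\end{equation}
\end{Proposition}

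The next three subsections prove this proposition.

\subsection{One deformation step}

For $|t|<\pi r/2$, put
\[
 b(t)=\Lambda r\tan(t/r),\qquad \sigma(t)=(\Lambda-1)\beta(|t|)\,t,\qquad h=b-\sigma .
\]
Then $|\sigma|\le C\eps$ and $-\Lambda\le\sigma'\le\Lambda-1$. Moreover, $b'=\Lambda+b^2/(\Lambda r^2)$, so $h'\ge1$.

Let $f^1,\dots,f^m$ be the coordinates of $f$, and put $g_{(0)}=g$. For $a=1,\dots,m$ in turn, apply Lemma~\ref{graph} in the metric $g_{(a-1)}$ to find $u^a$ with
\begin{equation}\label{eq}
 \dv V_a=h(s^a),\qquad s^a=u^a-f^a .
\end{equation}
Here $L_a$ and $V_a$ are formed from $u^a$ and $g_{(a-1)}$. Then put $g_{(a)}=g_{(a-1)}+du^a\otimes du^a$. We define
\[
 \hat g=g_{(m)},\qquad F=\pi(u),\qquad \nu=u-F,\qquad \xi=d\pi_u(s).
\]
Since $|s|<2r\sqrt m$, the map $F$ is defined, and $\pi(f+ts)$ is a homotopy from $f$ to $F$. Since $|du^a|_{\hat g}\le1$, we have $|dF|_{\hat g}\le2\sqrt m$.

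From now on, norms, adjoints and covariant derivatives refer to $g$ unless we indicate otherwise. Put $p=du$, $q=dF$ and $P=qq^*$, and form $A$ and $H$ from $q$. Put
\[
 \rho=(|s|^2+|p|^4)^{1/2},\qquad \beta_1=\beta(\rho),\qquad k=\Lambda-(\Lambda-1)\beta_1\in[1,\Lambda].
\]
Let $\mathbf L=\sum_aL_a$, and fix $L_*\ge2m$ with $2(L_*-m)\ge4mK\Lambda+\Lambda K^2+1$. Let $\chi$ be a fixed smooth function of $\mathbf L$ with values in $[0,1]$, equal to $1$ for $\mathbf L\le L_*$ and to $0$ for $\mathbf L\ge2L_*$. We take $Z=Z_0+Z_1+Z_2$, where
\begin{gather*}
 Z_0=\chi\sum_a\sigma(s^a)V_a,\qquad Z_1=-\beta_1\,q^*W_1'(P)\xi,\\
 Z_2=-\beta_1\sum_{i,j}\langle A_{ij},\partial_j\nu\rangle e_i-\Big(\frac\Lambda k-1\Big)\sum_i\langle H,\partial_i\nu\rangle e_i .
\end{gather*}
The field $Z_1$ is Lipschitz and the other two are smooth. Both $Z_1$ and $Z_2$ are supported in $\{\rho\le\eps\}$, which lies in the open set
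\[
 \mathcal S=\{|s|+|p|<\delta\}.
\]

Let $\hat P=q\,\hat g^{-1}q^*$ be the endomorphism $P_F$ computed in $\hat g$, and put
\[
 D=R(\hat g,\mu)-R(g,\mu)+2\dv Z_0+\Lambda\big(|df|^2-|dF|_{\hat g}^2\big).
\]
Then
\begin{equation}\label{split}
 \mathcal E=D+2\dv(Z_1+Z_2)-|Z|_{\hat g}^2+W_1(\hat P)-W_1(P_f).
\end{equation}
We sum \eqref{graphid} over $a$ and use \eqref{eq}. A subscript $a$ on $h$, $b$, $\sigma$ or their derivatives means evaluation at $s^a$. This gives
\begin{equation}\label{D}
\begin{split}
 D=G&+\sum_a\Big(h_a^2+2\chi\sigma_ah_a+2\big(b_a'-(1-\chi)\sigma_a'\big)V_a(s^a)+2\sigma_aV_a(\chi)\Big)\\
 &+\Lambda\big(|df|^2-|dF|_{\hat g}^2\big),
\end{split}
\end{equation}
where $G\ge0$ is the sum over $a$ of the last two terms of \eqref{graphid}. On $\{\mathbf L\le L_*\}$, this becomes
\begin{equation}\label{D2}
 D=G+\sum_a\big(b_a^2-\sigma_a^2+2b_a'V_a(s^a)\big)+\Lambda\big(|df|^2-|dF|_{\hat g}^2\big).
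\end{equation}

\subsection{The estimate outside $\mathcal S$}\label{outer}

On the support of $\chi$, all the metrics $g_{(a)}$ are equivalent up to a factor $C$. Hence $|Z_0|_{\hat g}\le C\eps$ and $|V_a(\chi)|\le C\sqrt G$ everywhere.

Suppose first that $\mathbf L\ge L_*$. We have $V_a(s^a)\ge L_a-1-K$. The coefficient $b_a'-(1-\chi)\sigma_a'$ lies in $[1,2b_a']$. Also $\sigma_ah_a\ge0$ and $h_a^2\ge\frac12b_a^2-\sigma_a^2$. By \eqref{Lambda}, $4Kb_a'\le4K\Lambda+\frac12b_a^2$. Thus \eqref{D} gives
\[
 D\ge2(\mathbf L-m)-4mK\Lambda-\Lambda K^2-C\eps^2\ge1-C\eps^2 .
\]

Suppose next that $\mathbf L\le L_*$. Put $v_a=|V_a|_{g_{(a-1)}}=|du^a|_{g_{(a)}}$, so that $L_a=(1-v_a^2)^{-1/2}\ge1+\frac12v_a^2$. Then
\[
 2V_a(s^a)=2L_av_a^2-2V_a(f^a)\ge v_a^2+v_a^4-|df^a|^2 .
\]
By \eqref{Lambda}, $(b_a'-\Lambda)|df^a|^2\le\frac12b_a^2$. Moreover, $|b_a|\ge\Lambda|s^a|$ and $|dF|^2_{\hat g}\le(1+C_0|s|)\sum_av_a^2$. So \eqref{D2} gives
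\[
 D\ge\tfrac12\Lambda^2|s|^2+\Lambda\sum_av_a^4-\Lambda C_0|s|\sum_av_a^2-C\eps^2
 \ge|s|^2+\sum_av_a^4-C\eps^2 .
\]
Here $v_a\ge|du^a|/C$.

In both cases, \eqref{Wsmall} and \eqref{split} show that $\mathcal E\ge\delta^4/C-C\eps^2$ outside $\mathcal S$. Since $|dF|_{\hat g}\le2\sqrt m$, this proves \eqref{goal} outside $\mathcal S$, once $\eps$ is small in terms of $\delta$.

\subsection{The estimate in $\mathcal S$}

In $\mathcal S$ we have $\mathbf L\le L_*$. Put
\[
 E=\rho+|ds|+|\nabla^2u| .
\]
We will bound $\mathcal E$ from below by a positive multiple of $E^2$, up to an error $O(\delta E^2)$. All implied constants are of the type $C$. In particular, they do not involve the curvature of $g$, the density $\mu$, or second derivatives of $f$. We use freely that $|s|,|p|,\eps\le\delta$, that $|s|,|p|^2\le E$, and that $|q|\le2|p|$.

\medskip\noindent\emph{Step 1: the equation.}
We can write $V_a=\sum_bc_{ab}\nabla u^b$, where the $c_{ab}$ are smooth functions of the inner products $\langle du^i,du^j\rangle$ and $c_{ab}=\delta_{ab}+O(|p|^2)$. Taking the divergence in \eqref{eq} gives $|\Delta_\mu u|\le CE$ and $\Delta_\mu u^a=h_a+O(\delta E)$. By \eqref{slow},
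\[
 |\beta(|s^a|)-\beta_1|\,|s^a|\le\eps|s^a|\log(\rho/|s^a|)\le\eps\rho .
\]
Therefore
\begin{equation}\label{lin}
 b_a=\Lambda s^a+O(\delta E),\qquad \sigma_a=(\Lambda-k)s^a+O(\delta E),\qquad \Delta_\mu u=ks+O(\delta E).
\end{equation}
The connections of $g_{(a)}$ and $g$ differ by $O(|p||\nabla^2u|)$. Hence $G\ge|\nabla^2u|^2-C\delta E^2$.

\medskip\noindent\emph{Step 2: tangential and normal parts.}
From $d\nu=(1-d\pi_u)ds+(d\pi_f-d\pi_u)df$ we get $|d\nu|\le CE$. Let $B$ be the second fundamental form of $F$ as a map to $N$, and let $\tau=\tr B-dF(\nabla\phi)$ be its weighted tension field. Then
\begin{align*}
 B+A&=\nabla^2F=d\pi_u(\nabla^2u)+d^2\pi_u(p,p),\\
 \tau+H&=\Delta_\mu F=d\pi_u(\Delta_\mu u)+\tr d^2\pi_u(p,p).
\end{align*}
At the point $F$, the map $d\pi$ is the orthogonal projection onto $TN$, and $d^2\pi$ restricts to $\II$ on $TN$. Also $p=q+d\nu$ and $|\nu|\le|s|$. So, up to errors $O(\delta E)$, the tangential and normal parts at $F$ are as follows:
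\[
\begin{array}{c|cc}
 &\text{tangential}&\text{normal}\\ \hline
 \nabla^2u&B&A+\nabla^2\nu\\
 \Delta_\mu u&\tau&H+\Delta_\mu\nu\\
 s&\xi&\nu
\end{array}
\]
All entries are $O(E)$. By \eqref{lin},
\begin{equation}\label{parts}
 k\xi=\tau+O(\delta E),\qquad k\nu=H+\Delta_\mu\nu+O(\delta E).
\end{equation}
Since $\hat g=g+p^*p$, we also have
\begin{equation}\label{Phat}
 \hat P=P-qp^*pq^*+O(|q|^2|p|^4)=P-P^2+O(\delta E^2).
\end{equation}

\medskip\noindent\emph{Step 3: the term $D$.}
In \eqref{D2} we have $\sum_a2b_a'V_a(s^a)=2\Lambda\langle p,ds\rangle+O(\delta E^2)$, and
\[
 2\langle p,ds\rangle+|df|^2=|p|^2+|ds|^2 .
\]
Differentiating $\langle\partial_iF,\nu\rangle=0$ gives $\langle q,d\nu\rangle=-\langle H,\nu\rangle$. Hence $|p|^2\ge|q|^2-2\langle H,\nu\rangle$. Together with \eqref{lin} and \eqref{Phat}, this yields
\[
 D\ge|B|^2+|A+\nabla^2\nu|^2+k(2\Lambda-k)\big(|\xi|^2+|\nu|^2\big)-2\Lambda\langle H,\nu\rangle+\Lambda\big(|ds|^2+|P|^2\big)-C\delta E^2 .
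\]
By \eqref{parts},
\[
 k(2\Lambda-k)|\nu|^2-2\Lambda\langle H,\nu\rangle
 =-|H|^2+2\Big(\frac\Lambda k-1\Big)\langle H,\Delta_\mu\nu\rangle+\Big(\frac{2\Lambda}k-1\Big)|\Delta_\mu\nu|^2+O(\delta E^2).
\]

\medskip\noindent\emph{Step 4: the field $Z_2$.}
The derivatives of $A$ and $H$ are $O(|p|E)$. So is the weighted divergence of $A$, in which $\phi$ enters only through $\tau$. Next, $|d\rho|\le CE$ gives $|d\beta_1|+|dk|\le C\eps E/\rho$, while $|A|\le C\rho$. Thus
\[
 \dv Z_2=-\beta_1\langle A,\nabla^2\nu\rangle-\Big(\frac\Lambda k-1\Big)\langle H,\Delta_\mu\nu\rangle+O(\delta E^2).
\]
We complete the square and use $\beta_1(2-\beta_1)\ge\beta_1$ to obtain
\begin{equation}\label{DZ}
\begin{split}
 D+2\dv Z_2\ge{}&|B|^2+k(2\Lambda-k)|\xi|^2+\Lambda\big(|ds|^2+|P|^2\big)+\beta_1|A|^2-|H|^2\\
 &+|\nabla^2\nu+(1-\beta_1)A|^2+|\Delta_\mu\nu|^2-C\delta E^2 .
\end{split}
\end{equation}

\medskip\noindent\emph{Step 5: the terms involving $W_1$.}
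Put $\beta_2=\beta(|q|/\eps_0)$ and $S=\Lambda-\Ric-\alpha-\frac1{50}w'(P)$. Then $W_1'(P)=\beta_2S+O(\eps)$, and the second derivative of $W_1$ in $P$ is $O(1/\tr P)$. So \eqref{Phat} gives
\begin{equation}\label{W1a}
 W_1(\hat P)=W_1(P)-\beta_2\langle S,P^2\rangle+O(\delta E^2).
\end{equation}

To compare $W_1(P)$ with $W_1(P_f)$, regard $W_1(P)$ as a function $\widetilde W(u,p)$, by means of $F=\pi(u)$ and $q=d\pi_u\,p$. This function is $C^{1,1}$, and $W_1(P_f)=\widetilde W(u-s,p-ds)$. Half of the second derivative of $W_0$ in $q$ is at least $(1-\frac{18}{50})|\dot q|^2$. By \eqref{slow}, half of the second derivative of $W_1$ in $q$ is therefore at most $(\Lambda-\frac12+C\eps)|\dot q|^2$. Moreover, $|\partial_u\partial_p\widetilde W|\le C|p|$ and $|\partial_u^2\widetilde W|\le C|p|^2$. On the segment from $p$ to $p-ds$, the norm is at most $|p|+|ds|$. Taylor's formula now gives
\begin{equation}\label{W1b}
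 W_1(P)-W_1(P_f)\ge d\widetilde W_{(u,p)}(s,ds)-\big(\Lambda-\tfrac12\big)|ds|^2-C\delta E^2 .
\end{equation}
The first term on the right is the derivative of $W_1$ along the family of maps $\pi(u+ts)$, whose variation field is $\xi$. Hence
\[
 d\widetilde W_{(u,p)}(s,ds)=2\dv(q^*W_1'\xi)-2\langle\mathcal L,\xi\rangle,\qquad
 \mathcal L=W_1'\tau+\sum_i(\nabla_iW_1')q_i-\tfrac12\nabla^NW_1 .
\]
Here $\nabla^NW_1$ is the gradient in the base point, with $P$ kept parallel. By \eqref{slow}, the terms of $\mathcal L$ in which $\beta$ is differentiated are $O(\eps E)$. Therefore
\[
 \mathcal L=\beta_2\big(S\tau-\Gamma(P)-J\big)+O(\delta E),\qquad J=\frac1{50}\sum_i(\nabla_iw')q_i,
\]
and $|J|\le\frac{16}{50}|B|$ by Lemma~\ref{wlemma}. Almost everywhere on $\{q=0\}$, the quantities $B$, $\tau$ and $\dv(q^*W_1'\xi)$ vanish. There all these formulas hold with $w'$ and $J$ replaced by zero.

Where $\beta_1<1$ we have $\rho\ge\eps_0$, so $(1-\beta_1)\big(W_1(\hat P)-W_1(P_f)\big)=O(\delta E^2)$ by \eqref{Wsmall}. Where $d\beta_1\ne0$ and $W_1'\neq0$, we have $|q|\le\eps\eps_0\le\eps\rho$. Hence the derivative of $\beta_1$ contributes only $O(\delta E^2)$ to $\dv Z_1$. Put $\omega=\beta_1\beta_2$. Multiplying \eqref{W1a} and \eqref{W1b} by $\beta_1$, we obtain
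\begin{equation}\label{W1c}
\begin{split}
 W_1(\hat P)-W_1(P_f)+2\dv Z_1\ge{}&-\omega\langle S,P^2\rangle-2\omega\langle S\tau-\Gamma(P)-J,\xi\rangle\\
 &-\big(\Lambda-\tfrac12\big)|ds|^2-C\delta E^2 .
\end{split}
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
Put
\[
 T=\Lambda-\omega S=(1-\omega)\Lambda+\omega\big(\Ric+\alpha+\tfrac1{50}w'\big).
\]
Since $\omega\le\beta_1$, we have $T\ge k-\frac1{25}$. We add \eqref{DZ} and \eqref{W1c} and replace $\xi$ by $\tau/k$, using \eqref{parts}. The terms containing $B$ and $\tau$ are then
\begin{align*}
 &|B|^2+\frac2k\langle T\tau,\tau\rangle-|\tau|^2+\frac{2\omega}{k}\langle\Gamma(P)+J,\tau\rangle\\
 &\qquad\ge|B|^2+\tfrac{23}{25}|\tau|^2-\tfrac{16}{25}|B||\tau|-2\omega|\Gamma(P)||\tau|
 \ge\tfrac12|B|^2+\tfrac15|\tau|^2-2\omega|\Gamma(P)|^2 .
\end{align*}
By \eqref{Lambda} and Lemma~\ref{curv}, the terms that are quartic in $q$ satisfy
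\[
 \langle T,P^2\rangle+\beta_1|A|^2-|H|^2-2\omega|\Gamma(P)|^2\ge(1-\omega)|P|^2+\omega\alpha|P|^2\ge\alpha|P|^2 .
\]
Finally, $|Z|_{\hat g}\le C\delta E$. So \eqref{split} gives $\mathcal E\ge\mathcal M-C\delta E^2$, where
\[
 \mathcal M=\tfrac12|B|^2+\tfrac15|\tau|^2+\alpha|P|^2+\tfrac12|ds|^2+|\nabla^2\nu+(1-\beta_1)A|^2+|\Delta_\mu\nu|^2 .
\]
We have $|A|+|H|\le C|P|$ and $|p|^2\le C|P|+C\delta E$. Step 2 and \eqref{parts} then show that $E\le C\sqrt{\mathcal M/\alpha}+C\delta E$. If $\delta$ is small in terms of $\alpha$, it follows that $\mathcal E\ge\alpha E^2/C\ge\alpha|dF|_{\hat g}^4/C$ in $\mathcal S$. We fix such a $\delta$, and then fix $\eps$ as in Section~\ref{outer}. Proposition~\ref{step} is proved.

\subsection{Iteration}

The function $W_0$ is homogeneous of degree one in $P$. Hence, for $0<\eta\le1$, the difference $(1+\eta)^{-1}W((1+\eta)P)-W(P)$ is $O(\eta\tr P)$, and it vanishes for $\tr P\le\eps_0^4/2$. We can therefore fix $\eta\in(0,1]$ such that
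\[
 W((1+\eta)P)\le(1+\eta)\big(W(P)+c_1(\tr P)^2\big)\qquad\text{for all }P .
\]

Suppose that $|df|_g\le K$ and $\lambda(g,W_g(f))>c_0$. Choose $\mu$ by Lemma~\ref{spectral}(i), apply Proposition~\ref{step}, and put $g^+=(1+\eta)^{-1}\hat g$. By Lemma~\ref{spectral}(ii),
\[
 g^+\ge(1+\eta)^{-1}g,\qquad |dF|_{g^+}\le K,\qquad \lambda(g^+,W_{g^+}(F))>(1+\eta)c_0 .
\]
The pair $(g^+,F)$ satisfies the same hypotheses, so the step can be repeated with the same $\eta$.

Now let $g$, $f$ and $c$ be as in Theorem~\ref{deform}. Choose a constant $a>0$ so large that $|df|_{ag}\le\eps_0^2$. Then $W=W_0$ along $f$, so $\lambda(ag,W_{ag}(f))>c/a$. After $j$ steps we have a metric $g^{(j)}\ge a(1+\eta)^{-j}g$ and a map $f_j$ homotopic to $f$ with $|df_j|_{g^{(j)}}\le K$. Since $W\ge0$, we also have $\lambda(g^{(j)},0)>(1+\eta)^jc/a$. The metrics $g_j=a^{-1}(1+\eta)^jg^{(j)}$ satisfy
\[
 g_j\ge g,\qquad \lambda(g_j,0)>c,\qquad |df_j|_{g_j}^2\le aK^2(1+\eta)^{-j}.
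\]
This proves Theorem~\ref{deform}.

\section{Proof of Theorem~\ref{closed}}

We use the following result of Wang, Wang, Xie and Zhu \cite[Theorem~1.2]{WWXZ}, which for spin manifolds is due to Listing \cite{Listing}. Let $(X,g)$ be a closed connected oriented manifold of dimension $d\ge3$. If $F\colon X\to S^d$ is a smooth map of non-zero degree with $R_g\ge d(d-1)\|dF\|^2$, then $F$ is an isometry after $g$ is multiplied by a constant. In particular, the inequality cannot be strict everywhere. We need only a crude consequence.

\begin{Lemma}\label{crude}
Let $Y$ be a closed connected oriented Riemannian manifold of dimension $d\ge3$. There is a constant $C_Y$ such that
\[
 \lambda(g,0)\le C_Y\sup_X|dF|_g^2
\]
for every closed connected oriented $d$-manifold $(X,g)$ and every smooth map $F\colon X\to Y$ of non-zero degree.
\end{Lemma}

\begin{proof}
Composing with a fixed map $Y\to S^d$ of degree one, we may assume that $Y=S^d$. Let $\chi>0$ be the first eigenfunction of $-\frac{4(d-1)}{d-2}\Delta_g+R_g$. Its eigenvalue is at least $\lambda(g,0)$. So the metric $\chi^{4/(d-2)}g$ has scalar curvature at least $\chi^{-4/(d-2)}\lambda(g,0)$. The conformal change multiplies $\|dF\|^2$ by the same factor $\chi^{-4/(d-2)}$. Hence $C_Y=d(d-1)$ works.
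\end{proof}

If $0\le P\le1$, then \eqref{adm} and Lemma~\ref{wlemma} give
\begin{equation}\label{slack}
 R_N-W_N(P)=\langle\Ric,1-P\rangle-\frac{\kappa}{50}w(P)\ge\frac\kappa2\tr(1-P).
\end{equation}
Let $f$ be as in Theorem~\ref{closed}. Then $P_f\le1$, so $R_g-W_N(P_f)\ge\frac\kappa2\tr(1-P_f)\ge0$. Suppose that $P_f\neq1$ at some point. Then $\lambda(g,W_N(P_f))>c$ for some $c>0$. Theorem~\ref{deform} and Lemma~\ref{crude} give $c<C_N\sup|df_j|_{g_j}^2\to0$, a contradiction. Hence $P_f=1$ everywhere. So $f$ is a local isometry between closed connected manifolds, and therefore a Riemannian covering.

\section{Proof of Theorem~\ref{cone}}

\subsection{Reduction to a strict inequality}

Write $\Phi=(\varphi,\Theta)$, and put
\[
 t=\log\tan(\Theta/2),\qquad \tilde g=(\sin\Theta)^{-2}g,\qquad \mu=(\sin\Theta)^{-1}dv_g,\qquad \psi(t)=n\tanh t .
\]
The map $(\varphi,t)\colon(\Omega,\tilde g)\to N\times\R$ is proper and $1$-Lipschitz. The scalar curvature of the model is
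\[
 R_{g_0}=\frac{R_N-n(n-1)\cos^2\theta}{\sin^2\theta}+2n .
\]
The formula for a conformal change of metric gives
\[
 R(\tilde g,\mu)=\sin^2\Theta\,R_g-n\cos^2\Theta\,|d\Theta|_g^2\ge R_N\circ\varphi-\psi^2+2\psi' .
\]
From now on, norms and $P_\varphi$ refer to $\tilde g$. By \eqref{slack},
\[
 Q:=R(\tilde g,\mu)+\psi^2-2\psi'|dt|-W_N(P_\varphi)\ge\frac\kappa2\tr(1-P_\varphi)+2\psi'(1-|dt|)\ge0 .
\]
If $Q$ vanishes identically, then the $1$-Lipschitz map $(\varphi,t)$ satisfies $|d(\varphi,t)|^2=n+1$, so it is a local isometry. In that case $g=\Phi^*g_0$, and the proper map $\Phi$ is a Riemannian covering. We assume that $Q>0$ somewhere and derive a contradiction.

Let $\zeta\colon\R\to[0,1]$ be smooth and even, with support in $[-1,1]$ and $\zeta(0)=1$. Apply the Poincar\'e inequality on a compact connected domain containing $\{|t|\le1\}$ and a point where $Q>0$. We find $\eps>0$ such that
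\begin{equation}\label{poinc}
 \int_\Omega\big(4|d\chi|^2+Q\chi^2\big)\,d\mu\ge2\eps\int_\Omega\zeta(t)\chi^2\,d\mu
\end{equation}
for all compactly supported $\chi$. The solution of
\begin{equation}\label{riccati}
 2z'=z^2+2\psi z+\eps\zeta,\qquad z(0)=0,
\end{equation}
is odd and increasing. It blows up at a finite time $t_0>0$.

Choose a compact connected smooth domain $\Omega_1$ whose interior contains $\Omega_2=\{|t|\le t_0+2\}$. By \eqref{poinc}, the first Dirichlet eigenvalue of $-4\Delta_\mu+Q-\eps\zeta(t)$ on $\Omega_1$ is positive. Approximate the potential by a smooth one, let $\chi$ be the first eigenfunction, and put $\mu'=\chi^2\mu$. By \eqref{weight}, there is $c>0$ such that
\begin{equation}\label{strict}
 R(\tilde g,\mu')+\psi^2-2\psi'|dt|-\eps\zeta\ge W_N(P_\varphi)+4c\qquad\text{on }\Omega_2 .
\end{equation}
Let $X$ be the double of $\Omega_1$, and extend $\tilde g$, $\mu'$, $\varphi$ and $t$ smoothly from $\Omega_2$ to $X$. Sets defined by conditions on $t$ will always mean subsets of $\Omega_2$. Divergences now refer to $\mu'$.

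\subsection{A long neck}

Fix $r_1\in(0,1)$ smaller than the injectivity radius of $X$. For $x\in X$, let
\[
 v_x=-\big(r_1^2-\operatorname{dist}(x,\cdot)^2\big)^{-1}\qquad\text{on }B(x,r_1).
\]
The divergence of $(1+|dv_x|^2)^{-1/2}\nabla v_x$ is bounded in absolute value by a constant $C_1$ independent of $x$.

Multiply the right side of \eqref{riccati} by an even, compactly supported cutoff in $z$, with values in $[0,1]$, that equals $1$ for $|z|\le C_1+1$. Let $z$ now be the solution of the modified equation, and put $\Psi=\psi(t)+z(t)$. The function $z$ is odd and defined on $\R$. It satisfies $z\ge C_1+1$ on $[t_0,\infty)$ and $0\le2z'\le z^2+2\psi z+\eps\zeta$. Since $|dt|\le1$ on $\Omega_2$, \eqref{strict} gives
\begin{equation}\label{strict2}
 R(\tilde g,\mu')+\Psi^2-2|d\Psi|\ge W_N(P_\varphi)+4c\qquad\text{on }\Omega_2 .
\end{equation}

Let $\ell>1$ be large, and let $0<\delta<1/\ell$. By Lemma~\ref{graph}, there is a smooth function $y$ on $X$ with
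\[
 \dv\frac{\nabla y}{\sqrt{1+|dy|^2}}=\delta y-\Psi .
\]
Suppose that $t(x)=t_0+1$. Then $\Psi\ge C_1+1$ on $B(x,r_1)$. The function $y-v_x$ attains its minimum at an interior point $x'$ of this ball, and there $\delta y-\Psi\ge-C_1$. Since $v_x$ is largest at $x$, we get $y(x)\ge y(x')\ge1/\delta>\ell$. In the same way, $y<-\ell$ on $\{t=-t_0-1\}$.

Put $g'=\tilde g+dy\otimes dy$ and $\mathcal U=\{|t|<t_0+1,\ |y|<\ell\}$. The function $W_N$ is non-decreasing in $P$, because $\Ric+\frac\kappa{50}w'\ge0$. So passing from $\tilde g$ to $g'$ does not increase $W_N(P_\varphi)$. By \eqref{graphid} and \eqref{strict2}, if $\delta$ is small in terms of $\ell$, then
\begin{equation}\label{neck}
 R(g',\mu')\ge W_N(P_\varphi)+2c\qquad\text{on }\mathcal U,
\end{equation}
with $P_\varphi$ now computed in $g'$. Note that $|dy|_{g'}\le1$. The linear homotopy from $y$ to $t$ has no zeros on $\{|t|=t_0+1\}$. Hence $(\varphi,y)\colon\mathcal U\to N\times(-\ell,\ell)$ is a proper map of degree $\deg\Phi$.

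\subsection{Closing up the neck}

Fix a smooth function $\gamma\ge0$ supported in $(-1,1)$, positive on $[-\frac12,\frac12]$, with $|\gamma'|\le1$. For $a_0>0$, define $a=a_0+\ell\gamma(y/\ell)$ on $\mathcal U$ and $a=a_0$ elsewhere. Then $a$ is smooth and $|da|_{g'}\le1$. Equip $X\times S^2$ with the metric $\bar g=g'+a^2g_{S^2}$ and the density $\bar\mu=\mu'\otimes dv_{S^2}$. The warped product formula gives
\[
 R(\bar g,\bar\mu)=R(g',\mu')+\frac{2(1-|da|_{g'}^2)}{a^2}.
\]
The last term is nonnegative, and it equals $2/a_0^2$ outside $\mathcal U$. For small $a_0$, \eqref{neck} therefore gives $R(\bar g,\bar\mu)\ge W_N(P_\varphi)+2c$ on all of $X\times S^2$. By Lemma~\ref{spectral}(ii), $\lambda(\bar g,W_N(P_\varphi))>c$.

Fix a smooth map $G_0\colon\R\times S^2\to S^3$ of degree one that is constant outside $[-\frac12,\frac12]\times S^2$. Define $G(x,v)=G_0(y(x)/\ell,v)$ on $\mathcal U\times S^2$, and extend $G$ by the same constant to $X\times S^2$. Then $|dG|_{\bar g}\le C_2/\ell$, with $C_2$ depending only on $G_0$ and $\gamma$. The map
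\[
 (\varphi,G)\colon X\times S^2\to N\times S^3
\]
has degree $\pm\deg\Phi$.

Apply Theorem~\ref{deform} to $\varphi\colon(X\times S^2,\bar g)\to N$. The resulting metrics are larger than $\bar g$, so the bound on $dG$ persists. Applying Lemma~\ref{crude} to the maps $(\varphi_j,G)$ and letting $j\to\infty$, we find
\[
 c\le C_{N\times S^3}\,C_2^2\,\ell^{-2}.
\]
Since $c>0$ does not depend on $\ell$, this fails for large $\ell$. Theorem~\ref{cone} follows.

\appendix
\section{Graphs of prescribed weighted mean curvature}\label{app}

For completeness we prove Lemma~\ref{graph}, following \cite{OAI1,OAI2}.

The metric $g'$ is induced on the graph $\Sigma$ of $u$ in $X\times\R$. Put $v=1/L$. The vector $\mathbf n=(V,-v)$ is a unit normal, the second fundamental form is $\II_\Sigma=v\nabla^2u$, and the weighted mean curvature is
\[
 \mathsf h=\tr\II_\Sigma-\partial_{\mathbf n}\phi=\dv V .
\]
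Let $\mu_\Sigma=e^{-\phi}dv_{g'}$, and let $\Delta_\Sigma$ be the Laplacian of $g'$ weighted by $\mu_\Sigma$. Put
\[
 \mathsf Q=|\II_\Sigma|^2+(\Ric_{X\times\R}+\nabla^2\phi)(\mathbf n,\mathbf n).
\]
The Gauss equation gives
\[
 R(g',\mu_\Sigma)=R(g,\mu)+\mathsf h^2+|\II_\Sigma|^2-2\mathsf Q .
\]
Downward translation preserves $\mathsf h$. Its normal speed is $v$, and its tangential part projects to $-vV$. The formula for the variation of the weighted mean curvature therefore reads
\begin{equation}\label{jacobi}
 (\Delta_\Sigma+\mathsf Q)v=-v\,V(\mathsf h).
\end{equation}
Since $\mu=v\mu_\Sigma$, formula \eqref{weight} gives $R(g',\mu)=R(g',\mu_\Sigma)-2v^{-1}\Delta_\Sigma v+|d\log v|_{g'}^2$. These three identities imply \eqref{graphid}.

For existence, apply the continuity method to $\dv V=h(u-tf)$ for $t\in[0,1]$, starting from $u=0$. The linearization is elliptic with zeroth-order coefficient $-h'<0$, so it is invertible. The constants in the following estimates may depend on all the data, but not on $t$.

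At a maximum or a minimum of $u-tf$, comparison with $tf$ bounds $h(u-tf)$ from above or from below, respectively. So $u-tf$ stays in a compact subinterval of $I$, on which $h'$ is bounded above and below by positive constants. By \eqref{jacobi},
\[
 (\Delta_\Sigma+\mathsf Q)v=-h'\,(1-v^2)+t\,h'\,v\,V(f).
\]
Since $\mathsf Q$ is bounded below, we get $1-v^2\le Cv$ at a minimum of $v$. This bounds $|du|$, so the equation is uniformly elliptic. The De Giorgi--Nash and Schauder estimates \cite[Chapters~6 and~13]{GT} then bound all derivatives of $u$. Hence a smooth solution exists for $t=1$.

\end{document}
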